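\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}

\title{\textsc{Dimension-free $\varepsilon$-regularity for harmonic maps\\ and Yang--Mills fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves $\varepsilon$-regularity theorems for harmonic maps and their heat flow with constants independent of the dimension. For targets of sectional curvature at most one, the largest average energy on the unit ball of $\R^n$ which forces regularity at the center is shown to lie between $n/e$ and $(1+o(1))n$. Every nonconstant harmonic map from a round sphere of dimension at least two into such a target has at least $1/e$ times the energy of the identity. The gradient estimates and the energy gap extend to Yang--Mills connections, with constants that are also independent of the structure group.
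\end{abstract}

\section{Introduction}

Regularity theory for geometric variational problems rests on the principle that a singularity requires a definite amount of energy. For an energy minimizing map $u:B_R\subset\R^n\to N$ into a compact manifold, Schoen--Uhlenbeck \cite{SU} proved that $u$ is smooth near the origin whenever
\begin{equation}\label{eq:ratio}
 \frac{R^2}{n}\fint_{B_R}|du|^2
\end{equation}
is less than some $\varepsilon(n,N)>0$. The basic singular example is the map $x/|x|$ into $S^{n-1}$, for which \eqref{eq:ratio} equals $\frac{n-1}{n-2}$.

This theorem has been extended in many directions. Schoen \cite{S} proved the corresponding gradient estimate for smooth harmonic maps, and Evans \cite{E} and Bethuel \cite{Be} treated stationary maps. Struwe \cite{St} found the parabolic version, in which the ball is replaced by a Gaussian weight. For Yang--Mills connections and their flow, see \cite{U,P,N,CS,H}.

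The thresholds in these theorems depend on $n$. The usual argument passes from one ball to smaller balls with other centers, and each halving of the radius costs a factor $2^{n-2}$. The threshold it yields for \eqref{eq:ratio} is therefore exponentially small, whereas the example above only shows that it cannot be much larger than $1$. Which of these is the true order appears not to have been known.

The same problem arises for the links of singularities, which are harmonic maps from spheres. Here the Bochner formula of Eells--Sampson \cite{ES} gives a sharp lower bound for the \emph{maximum} of the energy density, and Bourguignon--Lawson \cite{BL} proved a pointwise gap for Yang--Mills connections. The density of a singularity, however, is determined by the \emph{average}.

This paper determines the order in both problems. Throughout, $N$ is a Riemannian manifold of any dimension with sectional curvature at most $1$, and
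\[
 H(y,\tau)=(4\pi\tau)^{-\frac n2}e^{-\frac{|y|^2}{4\tau}}.
\]

\begin{theorem}[Parabolic $\varepsilon$-regularity]\label{thm:flow}
For each $\theta\in(0,1/e)$ there is a constant $C$, depending only on $\theta$, with the following property. If $u:\R^n\times[-T,0]\to N$ is a smooth solution of the harmonic map flow with bounded gradient, and
\[
 \Theta:=2T\int_{\R^n}|du|^2(y,-T)\,H(y,T)\,dy\le\theta,
\]
then $|du|^2(0,0)\le C\,\Theta/T$.
\end{theorem}

\begin{theorem}[Elliptic $\varepsilon$-regularity]\label{thm:ball}
For each $\theta\in(0,1/e)$ there is a constant $C$, depending only on $\theta$, such that every smooth harmonic map $u:B_R\subset\R^n\to N$, $n\ge2$, satisfies
\[
 \frac{R^2}{n}\fint_{B_R}|du|^2\le\theta
 \quad\Longrightarrow\quad
 |du|^2(0)\le C\fint_{B_R}|du|^2.
\]
\end{theorem}

Both theorems are false for every $\theta>1$; see Appendix \ref{sec:examples}. The best universal threshold thus lies in $[1/e,1]$. Its exact value is not determined here.

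\begin{theorem}[Energy gap]\label{thm:gap}
Every nonconstant smooth harmonic map $\varphi:S^d\to N$, $d\ge2$, satisfies
\[
 \fint_{S^d}|d\varphi|^2\ge\frac de .
\]
That is, its energy is at least $1/e$ times that of the identity map of $S^d$.
\end{theorem}

\begin{corollary}[Stationary maps]\label{cor:stationary}
Let $N$ be compact, let $n\ge3$, and let $u\in W^{1,2}(B_R,N)$ be a stationary harmonic map. If $R^2\fint_{B_R}|du|^2\le n/e$, then $u$ is smooth near the origin.
\end{corollary}

The proofs also apply to connections. Equip the Lie algebra of the compact structure group with an invariant inner product, scaled so that $|[X,Y]|\le|X||Y|$. For a connection with curvature $F$, write $|F|^2=\sum_{i,j}|F_{ij}|^2$, summed over ordered pairs.

\begin{theorem}[Yang--Mills connections]\label{thm:YM}
For each $\theta\in(0,e^{-2})$ there is a constant $C$, depending only on $\theta$, such that the following hold.
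\begin{enumerate}
\item[(i)] If a smooth Yang--Mills flow on $\R^n\times[-T,0]$ has bounded curvature and
$\Theta:=4T^2\int|F|^2(y,-T)H(y,T)\,dy\le\theta$, then $|F|^2(0,0)\le C\,\Theta/T^2$.
\item[(ii)] If a smooth Yang--Mills connection on $B_R\subset\R^n$, $n\ge4$, satisfies $R^4\fint_{B_R}|F|^2\le\theta\, n(n-2)$, then $|F|^2(0)\le C\fint_{B_R}|F|^2$.
\item[(iii)] Every nonflat smooth Yang--Mills connection over $S^d$, $d\ge5$, satisfies $\fint_{S^d}|F|^2\ge (d-3)^2/e^2$.
\end{enumerate}
\end{theorem}

The order $d^2$ in (iii) is attained by the tangent bundle of $S^d$.

The difficulty in Theorems \ref{thm:flow} and \ref{thm:ball} is that the hypothesis concerns a single center. It is overcome by building a cutoff function out of the Gaussian density itself. The Cauchy--Schwarz inequality bounds the derivative of the density with respect to its center by the dissipation in the monotonicity formula, and optimizing over the scale bounds the dissipation. The resulting cutoff is combined with Schoen's point selection argument \cite{S} and Calabi's device of smooth support functions \cite{C}. The idea of deriving $\varepsilon$-regularity from the dependence of a Gaussian quantity on its base point is due, for Ricci flow, to Hein--Naber \cite{HN}; see also Bamler \cite{Ba}.

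Section \ref{sec:flow} proves a local estimate for both flows and deduces Theorem \ref{thm:flow}. Section \ref{sec:static} treats time-independent solutions and proves Theorems \ref{thm:ball} and \ref{thm:gap} and Corollary \ref{cor:stationary}. Each part of Theorem \ref{thm:YM} is proved together with its counterpart for maps.

\section{The flow equations}\label{sec:flow}

The two flows can be treated at once. For the harmonic map flow $\partial_tu=\sum_i\nabla_i\partial_iu$, set
\[
 k=1,\qquad w=|du|^2,\qquad V=\partial_tu,\qquad S(X)=du(X).
\]
For the Yang--Mills flow $\partial_tA_j=\sum_i\nabla_iF_{ij}$, set
\[
 k=2,\qquad w=|F|^2,\qquad V=\sqrt2\,\partial_tA,\qquad S(X)=\sqrt2\,F(X,\cdot).
\]
Write $S_i=S(e_i)$ and sum over repeated indices. In both cases,
\begin{equation}\label{eq:algebra}
 \langle S_i,S_i\rangle=kw,\qquad |S(X)|^2\le w|X|^2.
\end{equation}
The flow equation, together with the symmetry of $\nabla du$ or the Bianchi identity, gives the energy and stress identities
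\begin{align}
 \partial_tw&=2\partial_i\langle V,S_i\rangle-2|V|^2,\label{eq:energy}\\
 \partial_jw&=2\partial_i\langle S_i,S_j\rangle-2\langle V,S_j\rangle.\label{eq:stress}
\end{align}

For maps, the Bochner formula and the curvature bound on $N$ give
\[
 (\partial_t-\Delta)w\le2\sum_{i,j}|\partial_iu\wedge\partial_ju|^2\le2w^2.
\]
For connections, $(\partial_t-\nabla_l\nabla_l)F_{ij}=2[F_{il},F_{lj}]$. Since $\operatorname{tr}P^3\le(\operatorname{tr}P^2)^{3/2}$ for the symmetric matrix $P_{ij}=|F_{ij}|$, it follows that $(\partial_t-\Delta)w\le4w^{3/2}$. Thus, in both cases,
\begin{equation}\label{eq:bochner}
 (\partial_t-\Delta)w\le2k\,w^{1+\frac1k}.
\end{equation}

Let the flow be smooth on $B_R\times[-T,0]$. Fix $\chi\in C_c^\infty(B_R)$ with $0\le\chi\le1$, with $\chi=1$ on $B_{R/2}$, and with $|\nabla\chi|\le3/R$. Given a center $(x,t)$ and an earlier time $s\in[-T,t)$, put
\[
 \tau=t-s,\qquad d\nu=H(y-x,\tau)\,dy,\qquad Z=\frac{y-x}{2\tau},\qquad W=V-S(Z).
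\]
Define the density, the dissipation, and the localization error by
\begin{align}
 \Theta(x,t;s)&=(2\tau)^k\int\chi^2w\,d\nu,\\
 D(x,t;s)&=(2\tau)^k\int\chi^2|W|^2\,d\nu,\\
 E(x,t;s)&=(2\tau)^k\int\left(4|\nabla\chi|^2+2|Z||\nabla\chi|\right)w\,d\nu,
\end{align}
where the integrands are evaluated at $(y,s)$. The second statement of the next lemma is the local form of the monotonicity formulas in \cite{St,CS,H}.

\begin{lemma}\label{lem:derivatives}
The density satisfies
\begin{align}
 (\partial_t-\Delta_x)\Theta&=\frac{k}{\tau}\Theta,\label{eq:heat}\\
 -\partial_s\Theta&\ge D-E,\label{eq:monotone}\\
 |\nabla_x\Theta|^2&\le13\,\Theta\,(D+E).\label{eq:gradient}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{eq:heat} holds because the kernel solves the heat equation in $(x,t)$. As a function of $(y,s)$, the kernel satisfies $\nabla H=-ZH$ and $\partial_sH=\Div(ZH)$. Hence \eqref{eq:energy} and integration by parts give
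\begin{align*}
 \partial_s\int\chi^2w\,d\nu
 &=\int\left(2\chi^2\langle V,S(Z)\rangle-2\chi^2|V|^2-2\langle V,S(\nabla\chi^2)\rangle\right)d\nu\\
 &\qquad-\int\left(w\,Z\cdot\nabla\chi^2+\chi^2Z\cdot\nabla w\right)d\nu.
\end{align*}
By \eqref{eq:stress} and \eqref{eq:algebra}, the last term is
\[
 -\int\chi^2Z\cdot\nabla w\,d\nu
 =\int\Big(2\langle S(Z),S(\nabla\chi^2)\rangle-2\chi^2|S(Z)|^2
 +\frac k\tau\chi^2w+2\chi^2\langle V,S(Z)\rangle\Big)d\nu.
\]
The term containing $k/\tau$ cancels the derivative of $(2\tau)^k$. Therefore
\[
 -\partial_s\Theta=(2\tau)^k\int\left(2\chi^2|W|^2+2\langle W,S(\nabla\chi^2)\rangle+w\,Z\cdot\nabla\chi^2\right)d\nu.
\]
Since $2|\langle W,S(\nabla\chi^2)\rangle|\le\chi^2|W|^2+4|\nabla\chi|^2w$, this proves \eqref{eq:monotone}.

Next, for a unit vector $X$, another application of \eqref{eq:stress} gives
\begin{align*}
 X\cdot\nabla_x\Theta
 &=(2\tau)^k\int X\cdot\nabla(\chi^2w)\,d\nu\\
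 &=(2\tau)^k\int\left(w\,X\cdot\nabla\chi^2-2\langle S(\nabla\chi^2),S(X)\rangle-2\chi^2\langle W,S(X)\rangle\right)d\nu.
\end{align*}
The integrand is at most $6\chi|\nabla\chi|w+2\chi^2|W|\sqrt w$ in absolute value. By the Cauchy--Schwarz inequality, $|\nabla_x\Theta|\le3\sqrt{\Theta E}+2\sqrt{\Theta D}$, which implies \eqref{eq:gradient}.
\end{proof}

Given $\theta\in(0,e^{-k})$, fix $\delta\in(0,\frac12]$ so small that
\begin{equation}\label{eq:delta}
 (1-\delta)^{2k}e^{-k}-\delta>(1+2\delta)\theta.
\end{equation}

\begin{proposition}[Local estimate]\label{prop:local}
Let $nT\le R^2$ and $0<a\le\theta$. Suppose that $\Theta(0,0;-T)\le a$, and that
\begin{equation}\label{eq:error}
 E(x,t;s)\le\frac{\delta a}{T}\qquad\text{whenever }|x|\le\frac R4\text{ and }-T\le s<t\le0.
\end{equation}
Then
\[
 w(0,0)\le\frac a\theta\left(\frac{2500}{\delta^5\,T}\right)^k.
\]
\end{proposition}

\begin{proof}
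The proof constructs a cutoff function, selects a point where $w$ is nearly maximal, and compares $w$ there with a solution of the heat equation. By scaling, assume that $T=1$, so that $R^2\ge n$. Assume also that $w(0,0)>0$.

Let $Q=\overline{B_{R/4}}\times[-\frac14,0]$. For $(x,t)\in Q$ and $s\in[-1,-\frac12]$, define
\begin{equation}
 \eta_s(x,t)=1+\delta-\frac{\Theta(x,t;s)}{a}-4(s+1)+8t-\frac{32|x|^2}{R^2},
 \qquad \eta=\max_{s}\eta_s.
\end{equation}
Then $\eta_s$ is smooth in $(x,t,s)$ and $\eta$ is continuous. Moreover, $\eta\le1+\delta$, and $\eta(0,0)\ge\eta_{-1}(0,0)\ge\delta$. Since $\Theta\ge0$, the function $\eta_s$ is negative if $s=-\frac12$, if $t=-\frac14$, or if $|x|=R/4$.

Consider a point where $\eta>0$, and let $s$ attain the maximum there. Then $s<-\frac12$, so $\partial_s\eta_s\le0$; that is, $-\partial_s\Theta\le4a$. The positivity of $\eta_s$, together with \eqref{eq:monotone} and \eqref{eq:error}, gives
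\begin{equation}\label{eq:optimal}
 \Theta\le(1+\delta)a,\qquad D+E\le4a+2E\le5a.
\end{equation}
Thus $|\nabla_x\Theta|\le10a$ by \eqref{eq:gradient}. Using \eqref{eq:heat} and $R^2\ge n$, it follows that at this point and for this $s$,
\begin{equation}\label{eq:cutoff}
 |\nabla\eta_s|\le10+\frac{16}{R}\le26,\qquad
 (\partial_t-\Delta)\eta_s\le8+\frac{64n}{R^2}\le72.
\end{equation}

Let $(x_0,t_0)$ maximize $\eta_+^{2k}w$ on $Q$, and let $\eta_0>0$ and $w_0>0$ be the values of $\eta$ and $w$ there. Set
\[
 \mu=\frac{w_0^{1/k}}{(1-\delta)^2},\qquad
 K=\frac{5000}{(\delta\eta_0)^2},\qquad
 \sigma_0=\frac\delta K,\qquad
 \psi(r)=\left(\frac{(\eta_0-r)_+}{\delta\eta_0}\right)^3.
\]
Note that $\delta\eta_0\le1$ and $\sigma_0\le\frac14$. Fix $\sigma\in(0,\sigma_0]$, put $t_1=t_0-\sigma>-\frac12$, and consider the compact set
\[
 \Omega=\{(x,t)\in Q:\ t_1\le t\le t_0,\ \eta(x,t)\ge(1-\delta)\eta_0\}.
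\]
By the choice of $(x_0,t_0)$, the bound $w\le\mu^k$ holds on $\Omega$. Hence \eqref{eq:bochner} shows that $v=e^{-2k\mu(t-t_1)}w$ satisfies $v\le\mu^k$ and $(\partial_t-\Delta)v\le0$ on $\Omega$. Let
\[
 h(x,t)=\int\chi^2(y)\,w(y,t_1)\,H(y-x,t-t_1)\,dy
\]
be the nonnegative solution of the heat equation with initial value $\chi^2w$ at time $t_1$. The claim is that
\begin{equation}\label{eq:comparison}
 \Phi:=v-h-\mu^k\big(\psi(\eta)+K(t-t_1)\big)\le0\qquad\text{on }\Omega.
\end{equation}

This holds where $t=t_1$, since $v=h$ there. It also holds where $\eta=(1-\delta)\eta_0$, since $\psi(\eta)=1$ there. So if the claim fails, $\Phi$ attains its maximum at a point $p$ with $t>t_1$ and $\eta>(1-\delta)\eta_0$. In particular, $\Omega$ contains a backward parabolic neighborhood of $p$. Choose $s$ with $\eta_s(p)=\eta(p)$, and define $\Phi_s$ by replacing $\eta$ with $\eta_s$ in $\Phi$. As $\psi$ is nonincreasing, $\Phi_s\le\Phi$, with equality at $p$. The $C^2$ function $\Phi_s$ therefore has a maximum at $p$, and so $(\partial_t-\Delta)\Phi_s(p)\ge0$. On the other hand, \eqref{eq:cutoff} gives, at $p$,
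\[
 (\partial_t-\Delta)\psi(\eta_s)
 =\psi'\,(\partial_t-\Delta)\eta_s-\psi''\,|\nabla\eta_s|^2
 \ge-\frac{3\cdot72}{\delta\eta_0}-\frac{6\cdot26^2}{(\delta\eta_0)^2}>-K.
\]
Thus $(\partial_t-\Delta)\Phi_s(p)<0$. This contradiction proves \eqref{eq:comparison}.

Let $s_0$ attain the maximum defining $\eta(x_0,t_0)$. Since $s_0<t_1$, integrating \eqref{eq:monotone} and using \eqref{eq:error} and \eqref{eq:optimal} gives
\[
 (2\sigma)^kh(x_0,t_0)=\Theta(x_0,t_0;t_1)\le\Theta(x_0,t_0;s_0)+\delta a\le(1+2\delta)a.
\]
Now evaluate \eqref{eq:comparison} at $(x_0,t_0)$, where $\psi(\eta)=0$, and multiply by $(2\sigma)^k$. Writing $z=2\mu\sigma$ and using $K\sigma\le\delta$ yields
\begin{equation}
 z^k\left((1-\delta)^{2k}e^{-kz}-\delta\right)\le(1+2\delta)a
 \qquad\text{for all }0<z\le2\mu\sigma_0.
\end{equation}
By \eqref{eq:delta}, every such $z$ with $z\le1$ satisfies $z^k<a/\theta\le1$. In particular the value $z=1$ does not occur, so $2\mu\sigma_0<1$, and then $(2\mu\sigma_0)^k<a/\theta$. Since $2\sigma_0=\delta^3\eta_0^2/2500$, it follows that
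\[
 \delta^{2k}w(0,0)\le\eta_0^{2k}w_0\le(\eta_0^2\mu)^k\le\frac a\theta\left(\frac{2500}{\delta^3}\right)^k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow} and Theorem \ref{thm:YM}(i)]
Let $a\in(0,\theta]$ be any upper bound for the Gaussian density in the hypothesis. Then $\Theta(0,0;-T)\le a$ for every $R$. Since $\int|Z|\,d\nu\le\sqrt{n/(2\tau)}$,
\[
 E\le\left(\frac{36(2T)^k}{R^2}+\frac{6\sqrt n\,(2T)^{k-\frac12}}{R}\right)\sup w.
\]
Thus Proposition \ref{prop:local} applies for all sufficiently large $R$. Its conclusion does not involve $R$, and taking the infimum over $a$ finishes the proof.
\end{proof}

\section{Time-independent solutions}\label{sec:static}

In this section $V=0$ and $n\ge2k$. Equation \eqref{eq:stress} then says that
\begin{equation}\label{eq:stationary}
 \int\left(w\Div X-2\langle S_i,S_j\rangle\,\partial_iX_j\right)dy=0
\end{equation}
for every smooth compactly supported vector field $X$. Radial vector fields give the standard monotonicity formula \cite{P}: the function
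\begin{equation}\label{eq:balldensity}
 \vartheta(x,r)=\frac{r^{2k}}{c_k}\fint_{B_r(x)}w,
 \qquad\text{where}\quad c_1=n,\quad c_2=n(n-2),
\end{equation}
is nondecreasing in $r$. The following lemma explains the normalization.

\begin{lemma}\label{lem:gaussian}
Let $w\ge0$ be any locally integrable function on $\R^n$, and define $\vartheta$ by \eqref{eq:balldensity}. If $\vartheta(x,r)\le a$ for all $r>0$, then
\[
 (2\tau)^k\int w(y)H(y-x,\tau)\,dy\le a\qquad\text{for all }\tau>0.
\]
Equality holds if $\vartheta(x,\cdot)\equiv a$.
\end{lemma}

\begin{proof}
Regard $H$ as a function of the radius. By Fubini's theorem,
\[
 \int w(y)H(y-x,\tau)\,dy=\int_0^\infty\left(\fint_{B_r(x)}w\right)\frac{r}{2\tau}H(r,\tau)|B_r|\,dr.
\]
The measure $\frac r{2\tau}H(r,\tau)|B_r|\,dr$ has mass one and is proportional to $r^{n+1}e^{-r^2/4\tau}\,dr$. The integral of $r^{-2k}$ against it is therefore
$(4\tau)^{-k}\,\Gamma(\frac n2+1-k)/\Gamma(\frac n2+1)=(2\tau)^{-k}/c_k$.
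\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball} and Theorem \ref{thm:YM}(ii)]
Let $a=\vartheta(0,R)\le\theta$, which may be assumed positive. View the solution as a static flow, and set
\[
 \lambda=\frac{\delta}{504},\qquad T=\frac{\lambda R^2}{n}.
\]
The extension of $w$ by zero outside $B_R$ satisfies $\vartheta(0,r)\le a$ for every $r$. For $r\le R$ this is monotonicity, and for $r\ge R$ it follows from $n\ge2k$. Hence $\Theta(0,0;-T)\le a$ by Lemma \ref{lem:gaussian}.

It remains to check \eqref{eq:error}. Let $|x|\le R/4$ and $\tau\le T$, and put $q=R^2/(n\tau)$, so that $q\ge1/\lambda\ge1008$. On the support of $\nabla\chi$ one has $R/4\le|y-x|\le2R$, and therefore
\[
 4|\nabla\chi|^2+2|Z||\nabla\chi|\le\frac{36}{R^2}+\frac6\tau\le\frac{42}{\tau}.
\]
Since $H(\cdot,32\tau)$ has mass one, $|B_R|(4\pi\tau)^{-n/2}\le32^{n/2}e^{R^2/128\tau}$. On the same set, it follows that
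\[
 |B_R|\,H(y-x,\tau)\le32^{\frac n2}e^{\frac{R^2}{128\tau}-\frac{R^2}{64\tau}}\le\left(6e^{-\frac q{128}}\right)^n\le1.
\]
As $\fint_{B_R}w\le a\,n^kR^{-2k}$ and $T/\tau=\lambda q$, these bounds give
\[
 TE\le42\,\lambda q\left(\frac2q\right)^ka\le84\lambda a\le\delta a.
\]
Proposition \ref{prop:local} now yields
\[
 w(0)\le\frac1\theta\left(\frac{2500}{\delta^5\lambda}\right)^k\frac{n^k}{c_k}\fint_{B_R}w,
\]
and $n^k/c_k\le2$ in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap} and Theorem \ref{thm:YM}(iii)]
A nonconstant harmonic map from $S^2$ is a conformal branched minimal immersion. Its induced metric has curvature at most $1$, so its area is at least $4\pi$ by the Gauss--Bonnet theorem. Hence
\begin{equation}\label{eq:twosphere}
 \int_{S^2}|d\varphi|^2\ge8\pi,
\end{equation}
which settles the case $d=2$. In all remaining cases $d>2k$.

Let $g$ denote $|d\varphi|^2$ or $|F|^2$ on $S^d$, and let $M=g(x_0)>0$ be its maximum. Pull the solution back to $\R^n\setminus\{0\}$, $n=d+1$, by radial projection, so that $w=|x|^{-2k}g(x/|x|)$. Cutting off a vector field in $B_r$ produces an error $O(r^{d-2k})$ in \eqref{eq:stationary}, so that identity holds on all of $\R^n$. Monotonicity and Lemma \ref{lem:gaussian} give, for every $\sigma>0$,
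\begin{equation}\label{eq:upper}
 (2\sigma)^k\int w(y)H(y-x_0,\sigma)\,dy
 \le\lim_{r\to\infty}\vartheta(x_0,r)=\frac{n}{(n-2k)c_k}\fint_{S^d}g.
\end{equation}

To bound the left side from below, use the Bochner formulas on $S^d$. For maps and for connections they give, respectively,
\[
 \Delta g\ge2(d-1)g-\frac{2(d-1)}{d}g^2,
 \qquad\qquad
 \Delta g\ge4(d-2)g-4g^{\frac32}.
\]
Here the first uses $\sum_{i,j}|d\varphi(e_i)\wedge d\varphi(e_j)|^2\le\frac{d-1}{d}g^2$. Thus $\Delta g\ge-\beta g$, where
\[
 \beta=2(d-1)\left(\frac Md-1\right)\quad\text{if }k=1,
 \qquad
 \beta=4\left(\sqrt M-d+2\right)\quad\text{if }k=2.
\]
Evaluating at $x_0$ shows that $\beta\ge0$.

Let $X_\sigma$ be the diffusion on $\R^n$ with generator $\Delta$ starting at $x_0$. By the skew product decomposition \cite[\S7.15]{IM},
\[
 \frac{X_\sigma}{|X_\sigma|}=Y_{J_\sigma},\qquad J_\sigma=\int_0^\sigma\frac{dr}{|X_r|^2},
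\]
where $Y$ is the diffusion generated by the Laplacian of $S^d$ and is independent of the process $|X|$. The inequality $\Delta g\ge-\beta g$ implies $\mathbb E\,g(Y_r)\ge Me^{-\beta r}$ for all $r\geq 0$. Since $n\ge4$, the function $|x|^{-2}$ is superharmonic, so $\mathbb EJ_\sigma\le\sigma$. Since $\Delta\log|x|=(d-1)|x|^{-2}$, It\^o's formula gives $\mathbb E\log|X_\sigma|=(d-1)\mathbb EJ_\sigma$. Conditioning on $|X|$ and applying Jensen's inequality therefore yields
\[
 \int w(y)H(y-x_0,\sigma)\,dy
 \ge M\,\mathbb E\left[|X_\sigma|^{-2k}e^{-\beta J_\sigma}\right]
 \ge Me^{-\gamma\sigma},
 \qquad\gamma=\beta+2k(d-1).
\]
Taking $\sigma=k/\gamma$ in \eqref{eq:upper} gives
\begin{equation}
 \frac{n}{(n-2k)c_k}\fint_{S^d}g\ge M\left(\frac{2k}{e\gamma}\right)^k.
\end{equation}

For maps, $\gamma=2(d-1)M/d$ and the coefficient on the left is $1/(d-1)$. Hence $\fint g\ge d/e$. For connections, $\gamma=4(\sqrt M+1)$, the coefficient on the left is $1/((d-1)(d-3))$, and $\sqrt M\ge d-2$. Hence
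\[
 \fint_{S^d}g\ge\frac{(d-1)(d-3)}{e^2}\left(\frac{d-2}{d-1}\right)^2\ge\frac{(d-3)^2}{e^2}.\qedhere
\]
\end{proof}

A weakly harmonic map is called stationary if it satisfies \eqref{eq:stationary}. Two results on stationary maps into a compact manifold are needed for Corollary \ref{cor:stationary}. First, if $\vartheta(x,r)\to0$ as $r\to0$, then the map is smooth near $x$ \cite{Be}. Second, suppose that stationary maps $u_i$ converge weakly to $v$ in $W^{1,2}_{\mathrm{loc}}$ and that $|du_i|^2dy\rightharpoonup|dv|^2dy+m$. Then $m=\varrho\,\mathcal H^{n-2}|_\Sigma$ for an $(n-2)$-rectifiable set $\Sigma$, and $m$-almost everywhere $\varrho$ is at least $\int_{S^2}|d\varphi|^2$ for some nonconstant harmonic map $\varphi:S^2\to N$. This comes from Lin's blow-up analysis \cite{L}; by Naber--Valtorta \cite{NV}, $\varrho$ is in fact a finite sum of such energies.

\begin{proof}[Proof of Corollary \ref{cor:stationary}]
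Suppose that the origin is singular. Then $\vartheta_0=\lim_{r\to0}\vartheta(0,r)$ lies in $(0,1/e]$. Choose a sequence of blow-ups at the origin converging weakly to a map $v$, with energy measures converging to $\omega=|dv|^2dy+m$. For every $x$, the ratio
\[
 \frac{r^2\,\omega(B_r(x))}{n|B_r|}
\]
is nondecreasing in $r$. It is identically $\vartheta_0$ for $x=0$, so for every $x$ it tends to $\vartheta_0$ as $r\to\infty$. Hence it never exceeds $\vartheta_0$.

The volumes of the unit balls satisfy $n|B_1^n|=2\pi|B_1^{n-2}|$. If $m\ne0$, then at $m$-almost every point the limit of the ratio as $r\to0$ is at least $\varrho/2\pi$, which is at least $4$ by \eqref{eq:twosphere}. This is impossible. So the convergence is strong, and $v$ is a nonconstant stationary map, homogeneous of degree zero, whose density ratios are all at most $1/e$.

If $v$ has a singular point outside its subspace of translation invariance, repeat the argument there. This increases the dimension of that subspace, as in Federer's dimension reduction (see \cite{SU}). After finitely many steps one obtains a map
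\[
 v(x',x'')=\varphi(x'/|x'|),\qquad(x',x'')\in\R^{d+1}\times\R^{n-d-1},
\]
with density at most $1/e$ at the origin, where $\varphi:S^d\to N$ is smooth, harmonic, and nonconstant. Here $d\ge2$ because $v\in W^{1,2}_{\mathrm{loc}}$. By the equality case of Lemma \ref{lem:gaussian} and by Theorem \ref{thm:gap}, this density equals
\[
 2\tau\int|dv|^2(y)H(y,\tau)\,dy=\frac1{d-1}\fint_{S^d}|d\varphi|^2\ge\frac{d}{(d-1)e}>\frac1e,
\]
a contradiction.
\end{proof}

\appendix
\section{The equator map}\label{sec:examples}

The thresholds above can be compared with the rotationally symmetric harmonic maps studied by J\"ager--Kaul \cite{JK}. For $n\ge3$, let $u:\R^n\to S^n$ be the smooth harmonic map
\[
 u(x)=\left(\sin\alpha(r)\,\frac xr,\ \cos\alpha(r)\right),\qquad r=|x|,
\]
with $\alpha(0)=0$ and $\alpha'(0)=1$. With dots denoting derivatives in $\rho=\log r$, its equation is
\[
 \ddot\alpha+(n-2)\dot\alpha=(n-1)\sin\alpha\cos\alpha.
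\]

\begin{proposition}[Upper bound for the threshold]
Theorems \ref{thm:flow} and \ref{thm:ball} fail for every $\theta>1$.
\end{proposition}

\begin{proof}
The function $\dot\alpha^2-(n-1)\sin^2\alpha$ tends to zero as $\rho\to-\infty$ and has derivative $-2(n-2)\dot\alpha^2$. It is also bounded below by $-(n-1)$. Hence $\dot\alpha$ is bounded and square integrable. In particular, $|du|^2=r^{-2}(\dot\alpha^2+(n-1)\sin^2\alpha)$ is bounded. Moreover,
\[
 \vartheta(0,R)=\int_{-\infty}^{\log R}e^{(n-2)(\rho-\log R)}\left(\dot\alpha^2+(n-1)\sin^2\alpha\right)d\rho,
\]
and the contribution of $\dot\alpha^2$ tends to zero as $R\to\infty$. By monotonicity, $\vartheta(0,R)\le\frac{n-1}{n-2}$ for all $R$. By Lemma \ref{lem:gaussian}, the Gaussian densities at the origin obey the same bound.

If $\theta>1$ and $n$ is large, the hypotheses of both theorems therefore hold for all $R$ and $T$. Letting $R,T\to\infty$ in their conclusions would give $du(0)=0$, whereas $|du|^2(0)=n$.
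\end{proof}

Finally, the norm $|X|^2=-\operatorname{tr}X^2$ on $\mathfrak{so}(d)$ satisfies $|[X,Y]|\le|X||Y|$; see \cite{BL}. In this norm the Levi-Civita connection of $S^d$, which is Yang--Mills, has $|F|^2=2d(d-1)$. Thus Theorem \ref{thm:YM}(iii) is optimal up to an absolute factor.

\end{document}
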